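\documentclass{article}
\usepackage{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\hg}{\mathfrak{H}_g}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\dR}{\mathrm{dR}}
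\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}

\title{The dimension of the locus of supersingular Jacobians in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study Oort's question on the dimension of the intersection of the Torelli locus with the supersingular locus in $\A_g$. For every $g$, we prove that this dimension equals $\lfloor 3g/4\rfloor$ in all but finitely many characteristics. The proof includes a dimension bound for families of complex curves whose Jacobians lie in a proper weakly special subvariety.
\end{abstract}

\section{Introduction}

Let $p$ be a prime and let $k=\overline{\mathbb{F}}_p$. An abelian variety over an algebraically closed field of characteristic $p$ is \emph{supersingular} if it is isogenous to a power of a supersingular elliptic curve, and a curve is supersingular if its Jacobian is. Write $\Ss_g\subseteq\A_g$ for the supersingular locus in the moduli space of principally polarized abelian varieties over $k$, and $\M_g^{\sss}\subseteq\M_g$ for the locus of smooth supersingular curves. The \emph{Torelli locus} $\T_g\subseteq\A_g$ is the closed locus of Jacobians of curves of compact type. Its points are the products of Jacobians of smooth curves whose genera add up to $g$.

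This paper concerns a question of Oort (\cite[Remark 6.3]{Oort}, \cite[A.11]{LiOort}; see also \cite[\S1.1]{UY}): \emph{what is the dimension of $\T_g\cap\Ss_g$?}

By \cite{LiOort}, the locus $\Ss_g$ is pure of dimension $\lfloor g^2/4\rfloor$. This gives the answer for $g\leq 3$, where $\T_g=\A_g$. For $g\geq 9$, the codimension of $\Ss_g$ exceeds the dimension of $\T_g$, so a count of parameters gives no information. Oort observed that clutching curves of genus $3$ produces a family of dimension $2\lfloor g/3\rfloor$. In the other direction, supersingular curves have $p$-rank $0$, so the theorem of Faber and van der Geer \cite[Theorem 2.3]{FvdG} gives the upper bound $2g-3$ for $g\geq2$. Recently, Urbanik and Yang \cite{UY} gave a partial answer for $g\geq 16$: the positive-dimensional components of $\T_g\cap\Ss_g$, taken over all $p$, are not Zariski dense in the Torelli locus over $\Z$, and the complex points of their closure lie in finitely many proper Shimura subvarieties. This leaves open how large the components inside those subvarieties can be.

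Our main result determines the dimension for every $g$, once finitely many primes are excluded.

\begin{theorem}\label{thm:main}
For every $g\geq 1$ there is an integer $p_0(g)$ such that
\[
\dim(\T_g\cap\Ss_g)=\left\lfloor \frac{3g}{4}\right\rfloor
\]
in every characteristic $p>p_0(g)$. The inequality $\dim(\T_g\cap\Ss_g)\geq\lfloor 3g/4\rfloor$ holds for all $p$.
\end{theorem}

The proof does not give an explicit value of $p_0(g)$, and we do not decide whether equality holds at the remaining primes. For smooth curves, we obtain the following consequence.

\begin{corollary}\label{cor:main}
The following statements hold.
\begin{enumerate}
\item If $g\geq 2$ and $p>p_0(g)$, then every component of $\M_g^{\sss}$ has dimension at most $3g/4$.
\item If $p>p_0(5)$, then every component of $\M_5^{\sss}$ has dimension exactly $3$.
\end{enumerate}
\end{corollary}

\subsection{Structure of this paper}

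The lower bound comes from products of Jacobians of genus $4$, so the main task is the upper bound. For an irreducible complex subvariety $Y$ of $\A_g$, let $d(Y)$ be the dimension of the smallest weakly special subvariety containing $Y$. We show that if $w$-dimensional families of smooth supersingular curves exist for infinitely many $p$, then there is a complex family of Jacobians $Y$ with
\[
w\leq \dim Y-\tfrac12\, d(Y).
\]
We also show that the right-hand side is at most $3g/4$ whenever $Y$ lies in a proper weakly special subvariety. In the remaining case, a sharper form of the displayed inequality suffices.

The idea of constraining supersingular families by passing jets of the period map to characteristic $0$ and applying functional transcendence is due to Urbanik and Yang \cite{UY}. We add two estimates that apply inside every Shimura subvariety.

In Section~\ref{sec:complex}, we bound $2\dim Y-d(Y)$, using Satake's classification and a pencil of differentials of the kind that appears in Petri's analysis of canonical curves. In Section~\ref{sec:crystal}, we construct a horizontal flag in the de Rham cohomology of a supersingular family. This flag allows the Hodge filtration to move in at most half of the available directions. In Section~\ref{sec:dimension}, we combine these results with the Ax--Schanuel theorem to prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Appendix~\ref{app:tensors} records the standard facts about Hodge tensors that we use.

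\section{Families of Jacobians in a weakly special subvariety}\label{sec:complex}

Fix $g\geq 2$, and let $\A$ be the fine moduli scheme over $\Z[1/3]$ of principally polarized abelian varieties of dimension $g$ with level $3$ structure. In this section we work over $\C$.

Let $H$ be a rational symplectic space of dimension $2g$, which we think of as the first cohomology of an abelian variety. We regard the Siegel space $\hg$ as an open subset of the Grassmannian of Lagrangian subspaces $E\subset H_\C$, where $E$ is the space of holomorphic $1$-forms. Let $q:\hg\to\A(\C)$ be the uniformization of a connected component. A tangent vector $\xi$ at $E$ is a linear map $E\to H_\C/E$, which we can also view as a symmetric bilinear form on $E$. The kernel of the map is the radical of the form.

\subsection{Weakly special subvarieties and their tangent spaces}

\begin{definition}\label{def:ws}
Let $(G,X)$ be a Shimura subdatum of the Siegel datum, let $G'$ be a connected semisimple normal $\Q$-subgroup of $G$, and let $\tau\in X\cap\hg$. The orbit $D=G'(\R)^+\tau$ is a \emph{weakly special domain}, and $q(D)$ is a \emph{weakly special subvariety}.
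\end{definition}

Every irreducible subvariety $Y\subseteq\A_\C$ is contained in a smallest weakly special subvariety; see \cite{Moonen}. We denote the dimension of that subvariety by $d(Y)$. We call $Y$ a \emph{family of Jacobians} if its general point is the Jacobian of a smooth curve.

Let $D$ be as in Definition~\ref{def:ws} and let $E\in D$. Let $\s_1,\ldots,\s_r$ be the non-compact simple factors of the real Lie algebra of $G'$. Accordingly, $T_ED=\p_1\oplus\cdots\oplus\p_r$. Put $d_i=\dim\p_i$.

\begin{lemma}[{\cite{Satake}, \cite[\S1.3]{Deligne}}]\label{lem:satake}
There is a decomposition $H_\C=H_0\oplus H_1\oplus\cdots\oplus H_r$, coming from a decomposition of real Hodge structures, such that $\s_i$ acts trivially on $H_j$ for $j\neq i$. Write $\dim H_i=2g_i$. Each index $i\geq1$ is of one of the following types.
\begin{enumerate}
\item[(A)] $\s_i=\mathfrak{su}(a,b)$ with $2\leq a\leq b$, and $H_i$ is a sum of $m$ copies of the standard representation and $m$ copies of its dual. Here $g_i=m(a+b)$, $E\cap H_i=(\C^a)^m\oplus(\C^b)^m$, and $\p_i$ is the space of bilinear forms on $\C^a\times\C^b$.
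\item[(B)] $\s_i=\mathfrak{sp}(2n,\R)$ with $n\geq2$ (resp. $\mathfrak{so}^*(2n)$ with $n\geq5$), and $H_i$ is a sum of $m$ copies of the standard representation. Here $g_i=mn$, $E\cap H_i=(\C^n)^m$, and $\p_i$ is the space of symmetric (resp. alternating) forms on $\C^n$.
\item[(C)] Either $\s_i=\mathfrak{su}(1,n)$ with $n\geq1$ and $H_i$ is a sum of non-trivial exterior powers of the standard representation, or $\s_i=\mathfrak{so}(2,n)$ with $n\geq5$ and $H_i$ is a sum of spin or half-spin representations. Here $d_i=n$.
\end{enumerate}
\end{lemma}

We note three consequences. First, in types (A) and (B), a vector of $E\cap H_i$ is killed by $\xi\in\p_i$ if and only if each of its coordinates lies in the left or right kernel, as appropriate, of the form $\xi$.

Second, in type (C) we have
\begin{equation}\label{eq:typeC}
d_i\leq\tfrac32 g_i.
\end{equation}
Indeed, for $\mathfrak{su}(1,n)$, the two Hodge components of the $j$-th exterior power have dimensions $\binom nj$ and $\binom n{j-1}$, so $g_i\geq n$. For $\mathfrak{so}(2,n)$ with $n\geq5$, we have $g_i\geq2^{\lfloor (n-1)/2\rfloor}\geq 2n/3$.

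Third, decompose each $H_i$ with $i\geq1$ into irreducible $\s_i$-modules $V$ compatible with the Hodge decomposition. Then
\begin{equation}\label{eq:summands}
E=(E\cap H_0)\oplus\bigoplus_V(E\cap V),
\end{equation}
and every $E\cap V$ is non-zero. Each $\xi\in T_ED$ is induced by an endomorphism of $H_\C$ that kills $H_0$ and preserves every $V$. Hence $\ker\xi$ is the direct sum of its intersections with the summands in \eqref{eq:summands}.

\subsection{A pencil of differentials}

Let $C$ be a smooth complex curve of genus $g$ and let $E=H^0(C,K_C)$. Denote by $Q(C)$ the space of symmetric bilinear forms on $E$ that vanish on the kernel of the multiplication map $\Sym^2E\to H^0(C,2K_C)$. This is the image of the differential of the Torelli map. By a \emph{pencil} we mean a $2$-dimensional subspace of $E$.

\begin{lemma}\label{lem:pencil}
Suppose that $E=E_1\oplus E_2$ with both summands non-zero. Let $T\subseteq Q(C)$ be a subspace such that
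\[
\ker\xi=(\ker\xi\cap E_1)\oplus(\ker\xi\cap E_2)\qquad\text{for all }\xi\in T.
\]
Let $E''\subseteq E$ be a subspace of codimension $e$ and of dimension at least $2$, and let $\alpha\in E$ be general. Then there is a pencil $P\subseteq E''+\C\alpha$ such that
\[
\dim\{\xi\in T : P\subseteq\ker\xi\}\leq e.
\]
\end{lemma}

\begin{proof}
Put $E'=E''+\C\alpha$. Since $\alpha$ is general, $E'$ has no base points. If a pencil $P$ has base divisor $B$, then the base-point-free pencil trick \cite[Chapter III, \S3]{ACGH} identifies the kernel of $P\otimes E\to H^0(C,2K_C)$ with $H^0(C,B)$. Thus
\begin{equation}\label{eq:trick}
\dim (P\cdot E)=2g-h^0(C,B).
\end{equation}

Suppose that $C$ is hyperelliptic. The image of $\Sym^2E$ then has dimension $2g-1$. A general pencil $P\subseteq E'$ has $B=0$, so $P\cdot E$ equals this image. Hence no non-zero element of $Q(C)$ kills $P$.

Now suppose that $C$ is not hyperelliptic. We first check that $E'$ defines a map that is birational onto its image. Fix a non-zero $\omega\in E''$. The ratios of elements of $E''$ generate a subfield of $\C(C)$ of finite index, and only finitely many proper subfields of $\C(C)$ contain it. As the canonical map is birational, each of these subfields contains $\alpha/\omega$ only for $\alpha$ in a proper subspace of $E$. This proves the assertion.

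Let $n=\dim E'-2$, so that $g-e-2\leq n\leq g-2$. Choose general points $x_1,\ldots,x_n\in C$, and let $P\subseteq E'$ be the pencil of forms vanishing at all of them. By the general position theorem \cite[Chapter III, \S1]{ACGH}, the base divisor of $P$ is exactly $B=x_1+\cdots+x_n$. Since the points are general, $h^0(C,B)=1$. By Noether's theorem, $Q(C)$ is the dual of $H^0(C,2K_C)$. Therefore, by \eqref{eq:trick}, the space
\[
\Xi=\{\xi\in Q(C):P\subseteq\ker\xi\}
\]
has dimension $(3g-3)-(2g-1)=g-2$.

Let $\ell_i\in E^\vee$ be evaluation at $x_i$, with respect to a local coordinate. The squares $\ell_1^2,\ldots,\ell_n^2$ span an $n$-dimensional subspace $\Xi_0\subseteq\Xi$. We claim that $T\cap\Xi_0=0$.

Let $\ell_i'$ be the component of $\ell_i$ in $E_1^\vee$. The point $x_i$ is not a base point of $E_1$ or of $E_2$, so $\ell_i$ and $\ell_i'$ are linearly independent. The other points are general, the canonical curve is non-degenerate, and $n+1\leq g$. It follows that
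\begin{equation}\label{eq:independent}
\ell_i',\ell_1,\ldots,\ell_n\quad\text{are linearly independent for each }i.
\end{equation}
Suppose that $\xi=\sum c_j\ell_j^2$ lies in $T$ and that $c_i\neq0$. The annihilator of $\ker\xi$ is the span of those $\ell_j$ with $c_j\neq0$. By the hypothesis on $T$, this annihilator is stable under projection to $E_1^\vee$. It therefore contains $\ell_i'$, which contradicts \eqref{eq:independent}. This proves the claim, and we conclude that $\dim(T\cap\Xi)\leq g-2-n\leq e$.
\end{proof}

\subsection{Bounding the dimension of a family of Jacobians}

Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT} showed that a family of Jacobians with non-trivial endomorphisms has dimension at most $2g-2$. We need a bound that also takes the size of the ambient weakly special subvariety into account.

\begin{theorem}\label{thm:complex}
Let $Y\subseteq\A_\C$ be a family of Jacobians with $d(Y)<g(g+1)/2$. Then
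\[
2\dim Y-d(Y)\leq\tfrac32 g.
\]
\end{theorem}

\begin{proof}
Choose a weakly special domain $D$ of dimension $d=d(Y)$ with $Y\subseteq q(D)$. Take a general point of $Y$, corresponding to a smooth curve $C$, and lift the germ of $Y$ at that point to a germ at a point $E\in D$. We identify $E$ with $H^0(C,K_C)$. By generic smoothness, the tangent space $T$ of this germ has dimension $\dim Y$ and is contained in $Q(C)\cap T_ED$. We use the notation of Lemma~\ref{lem:satake}.

If $d\leq 3g/2$, the theorem follows from $\dim Y\leq d$. Otherwise, by \eqref{eq:typeC}, some index has type (A) or (B). We claim that \eqref{eq:summands} then has at least two non-zero summands. If it had only one, $H_\C$ would be a single standard representation of type (B). That representation carries an invariant symplectic form, so $\s_1=\mathfrak{sp}(2g,\R)$ and $D=\hg$, contrary to the hypothesis. Grouping the summands into two non-zero parts, we see that $T$ satisfies the hypothesis of Lemma~\ref{lem:pencil}.

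Call an index $i$ \emph{thin} if it has type (A), $d_i>3g_i/2$, and $a<5m/2$. Put $e_i=ma$ if $i$ is thin, and $e_i=0$ otherwise. Let $E''$ be obtained from \eqref{eq:summands} by omitting the summand $(\C^a)^m$ for each thin index. It has codimension $\sum e_i$ and dimension at least $2$. Let $P\subseteq E''+\C\alpha$ be the pencil given by Lemma~\ref{lem:pencil}, and put
\[
z_i=\dim\{\xi\in\p_i:P\subseteq\ker\xi\}.
\]
The condition $P\subseteq\ker\xi$ has codimension $\sum(d_i-z_i)$ in $T_ED$. Hence $\dim T\leq\sum(d_i-z_i+e_i)$, and
\[
2\dim Y-d\leq\sum_{i=1}^r c_i,\qquad\text{where }c_i=d_i-2z_i+2e_i.
\]
Since $\sum_{i\geq1} g_i\leq g$, it suffices to show that $c_i\leq 3g_i/2$ for every $i$. This is clear if $d_i\leq3g_i/2$, because then $e_i=0$. Assume that $d_i>3g_i/2$. There are three cases.

\begin{enumerate}
\item \emph{Type (B).} The assumption gives $n+1>3m$, so $u=n-2m\geq1$. The coordinates of the elements of $P$ span a subspace of $\C^n$ of dimension at most $2m$. For symmetric forms, this gives $z_i\geq u(u+1)/2$, and
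\[
\tfrac32g_i-c_i\geq\tfrac32mn-\tfrac12n(n+1)+u(u+1)
=\tfrac12\left((u^2-mu+m^2)+(m-1)^2+(u-1)\right)>0.
\]
For alternating forms, it gives $z_i\geq u(u-1)/2$, and
\[
\tfrac32g_i-c_i\geq\tfrac32mn-\tfrac12n(n-1)+u(u-1)
=\tfrac12\left(u^2-(m+1)u+2m(m+1)\right)>0,
\]
since the last quadratic polynomial in $u$ has negative discriminant.

\item \emph{Type (A), not thin.} Here $b\geq a\geq5m/2$. The coordinates of the elements of $P$ span subspaces of $\C^a$ and of $\C^b$ of dimension at most $2m$. Thus $z_i\geq(a-2m)(b-2m)$, and
\[
\tfrac32g_i-c_i\geq\left(a-\tfrac52m\right)\left(b-\tfrac52m\right)+\tfrac74m^2>0.
\]

\item \emph{Type (A), thin.} The inequality $ab>\frac32m(a+b)$ is equivalent to $\frac1a+\frac1b<\frac2{3m}$. Together with $a<5m/2$, it gives $a>3m/2$ and $b>15m/4$. The projection of $P$ to $(\C^a)^m$ is contained in the span of the projection of $\alpha$. So the coordinates of the elements of $P$ span at most $m$ dimensions in $\C^a$, and at most $2m$ dimensions in $\C^b$. Thus $z_i\geq(a-m)(b-2m)$, and
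\[
\tfrac32g_i-c_i\geq\left(a-\tfrac12m\right)b-\tfrac92ma+4m^2>\tfrac18m(17m-6a)>0.
\]
\end{enumerate}
In every case $c_i\leq3g_i/2$, as required.
\end{proof}

\section{The Hodge filtration of a supersingular family}\label{sec:crystal}

Let $\Omega\supseteq k$ be an algebraically closed field, let $O=W(\Omega)$, and let $A$ be a principally polarized abelian variety of dimension $g$ over $\Omega$. Put
\[
M=H^1_{\crys}(A/O),\qquad N=M[1/p],\qquad \overline M=M/pM=H^1_{\dR}(A/\Omega).
\]
Let $F$ be the Frobenius operator. The Hodge filtration $E\subset\overline M$ is the kernel of $F$ on $\overline M$. Its preimage in $M$ is therefore the lattice $M'=F^{-1}(pM)$.

The following definition lists the properties that $A$ inherits from a Shimura subvariety; see Appendix~\ref{app:tensors}.

\begin{definition}\label{def:structure}
A \emph{reductive structure} $(\G,\g')$ on $A$ consists of the following data.
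\begin{enumerate}
\item A connected reductive group scheme $\G\subseteq\GL(M)$ over $O$, which is the stabilizer of finitely many $F$-invariant tensors in $\bigoplus_j\End(M)^{\otimes j}$. We require that $\G_\Omega$ has a cocharacter acting with weight $0$ on $E$ and with weight $1$ on a complement of $E$.
\item A $\G$-stable direct summand $\g'\subseteq\End(M)$ such that $\g'[1/p]$ is $F$-stable and is self-dual as a representation of the generic fiber of $\G$.
\end{enumerate}
\end{definition}

Note that $\G$ is split and contains the scalars. We write $\overline{\g}'=\g'/p\g'$. For a subspace $\mathfrak a\subseteq\End(\overline M)$, let $t(\mathfrak a)$ be its image in $\Hom(E,\overline M/E)$. For a flag $\Phi$ in $\overline M$, let $\q_\Phi$ be the space of endomorphisms that preserve $\Phi$. Thus $t(\q_\Phi)$ is the tangent space at $E$ to the orbit of $E$ under the stabilizer of $\Phi$.

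\subsection{A flag compatible with Frobenius}

By a \emph{valuation} on $N$ we mean a function of the form
\[
v\Big(\sum a_je_j\Big)=\min_j\,(\operatorname{ord}_p(a_j)+r_j)
\]
for some basis $(e_j)$ of $N$ and real numbers $r_j$. Such a basis is called \emph{orthogonal}. A valuation $v$ defines a flag $\Phi_v$ in $\overline M$, whose members are the images of the lattices $\{y\in M:v(y)\geq r\}$ for $r\in\R$.

If $(e_j)$ is an orthogonal basis of $M$, then the numbers $v(e_j)$ are the jumps of this filtration, counted with multiplicity. In particular, the multiset of values on an orthogonal basis of a lattice depends only on the lattice and on $v$.

Let $S\subseteq\G$ be a split maximal torus over $O$, with weight decomposition $M=\bigoplus M_\chi$, and let $\lambda$ be a real cocharacter of $S$. Let $v_{S,\lambda}$ be the valuation for which a basis of $M$ consisting of weight vectors is orthogonal, with value $\chi(\lambda)$ on the basis vectors of weight $\chi$. Denote the set of all these valuations by $\mathcal B(\G,M)$.

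We use the following facts from Bruhat--Tits theory \cite{BT,Landvogt}. The valuations on $N$ form the extended building of $\GL(N)$, which is a CAT(0) space. The subset $\mathcal B(\G,M)$ is the image of the extended building of the generic fiber of $\G$; it is complete, convex, and stable under $\G(O[1/p])$. An isometry of a complete CAT(0) space that has a bounded orbit has a fixed point.

\begin{lemma}\label{lem:fixed}
Suppose that $A$ is supersingular and has a reductive structure $(\G,\g')$. Then there is a valuation $v\in\mathcal B(\G,M)$ such that
\begin{equation}\label{eq:half}
v(Fy)=v(y)+\tfrac12\qquad\text{for all }y\in N.
\end{equation}
\end{lemma}

\begin{proof}
Define an isometry $\varphi$ of the space of valuations by $(\varphi v)(y)=v(F^{-1}y)+\frac12$. We must find a fixed point of $\varphi$ in $\mathcal B(\G,M)$.

Lift the cocharacter in Definition~\ref{def:structure} to a cocharacter $\mu$ of $\G$. Then $M'=\mu(p)M$. Thus $M'$ and $pM$ are both translates of $M$ under $\G(O[1/p])$, and using either of them in place of $M$ produces the same set $\mathcal B(\G,M)$. The operator $F$ fixes the tensors defining $\G$ and carries $M'$ onto $pM$, so it preserves this set. Adding a constant to a valuation also preserves it, since $\G$ contains the scalars. Hence $\varphi$ preserves $\mathcal B(\G,M)$.

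As $A$ is supersingular, $N$ has a basis fixed by $F^2/p$. The lattices $(F^2/p)^nM$, for $n\in\Z$, therefore lie between $p^cM$ and $p^{-c}M$ for some $c$. This says that the orbit under $\varphi^2$ of the valuation defined by $M$ is bounded. Its orbit under $\varphi$ is then bounded as well, and the fixed point theorem applies.
\end{proof}

The count in the next proposition is an elementary case of the semismallness estimate for convolution in the affine Grassmannian; compare \cite{MV}.

\begin{proposition}\label{prop:half}
Let $v$ be as in Lemma~\ref{lem:fixed} and put $\Phi=\Phi_v$. Then
\[
\dim\big(t(\overline\g')\cap t(\q_\Phi)\big)\leq\tfrac12\dim t(\overline\g').
\]
If $\G=\GSp(M)$ and $\g'=\mathfrak{sp}(M)$, then the left-hand side is at most $\lfloor g^2/4\rfloor$.
\end{proposition}

\begin{proof}
Write $v=v_{S,\lambda}$. We first arrange that $S$ is also adapted to $E$. Let $\mathcal P\subseteq\G$ be the parabolic subgroup that preserves the submodules $\bigoplus_{\chi(\lambda)\geq r}M_\chi$. Every element of $\mathcal P(O)$ preserves $v$. The stabilizer of $E$ in $\G_\Omega$ is also parabolic, so it shares a maximal torus with $\mathcal P_\Omega$. This torus is conjugate to $S_\Omega$ by an element of $\mathcal P(\Omega)$, which lifts to $\mathcal P(O)$. After conjugating $(S,\lambda)$ by such a lift, we may assume that $S_\Omega$ stabilizes $E$. Then $S$ has a cocharacter $\mu$ with weight $0$ on $E$ and weight $1$ on a complement, and $M'=\mu(p)M$.

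Choose a basis $(X_j)$ of $\g'$ consisting of weight vectors, with weights $\alpha_j$. By self-duality, the multiset $\{\alpha_j\}$ is invariant under negation. We have $\alpha_j(\mu)\in\{-1,0,1\}$; put $J=\{j:\alpha_j(\mu)=1\}$. The images of the $X_j$ with $j\in J$ form a basis of $t(\overline\g')$. The space $t(\q_\Phi)$ is the sum of those weight spaces of $\Hom(E,\overline M/E)$ whose weight is non-negative on $\lambda$. Therefore
\begin{equation}\label{eq:count}
\dim t(\overline\g')=\#J,\qquad
\dim\big(t(\overline\g')\cap t(\q_\Phi)\big)=\#\{j\in J:\alpha_j(\lambda)\geq0\}.
\end{equation}

The valuation $v$ induces the operator valuation on $\End(N)$. For this valuation, $(X_j)$ is an orthogonal basis of $\g'$ with values $\alpha_j(\lambda)$. Similarly, $(p^{\alpha_j(\mu)}X_j)$ is an orthogonal basis of $\g'[1/p]\cap\End(M')$ with values $\alpha_j(\lambda)+\alpha_j(\mu)$. By \eqref{eq:half}, conjugation by $F$ preserves the operator valuation. Since $FM'=pM$, it carries the second lattice onto the first. The two multisets of values are therefore equal. Comparing the sums of their absolute values, and using invariance under negation, we find that
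\[
\sum_{j\in J}\big(|\alpha_j(\lambda)+1|-|\alpha_j(\lambda)|\big)=0.
\]
Every term is at least $-1$, and the terms with $\alpha_j(\lambda)\geq0$ equal $1$. So at most half of the terms have $\alpha_j(\lambda)\geq0$. By \eqref{eq:count}, this proves the first statement.

Now let $\G=\GSp(M)$ and $\g'=\mathfrak{sp}(M)$. Let $\nu$ be the similitude character and let $\chi_1,\ldots,\chi_g$ be the weights of $S$ on $E$. The other weights on $M$ are $\nu-\chi_i$, and the weights indexed by $J$ are $\nu-\chi_i-\chi_j$ for $i\leq j$. Adding a constant to $v$, we may assume that $\nu(\lambda)=0$. Put $y_i=\frac14-\chi_i(\lambda)$.

The values of $v$ on an orthogonal basis of $M$ are $\frac14-y_i$ and $y_i-\frac14$. Those for $M'$ are $\frac14-y_i$ and $y_i+\frac34$. The operator $F/p$ carries $M'$ onto $M$ and lowers values by $\frac12$. Hence the element $f(z)=\sum_iz^{y_i}$ of the group ring $\Z[\R]$ satisfies
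\[
z^{-1/4}f(z^{-1})+z^{1/4}f(z)=z^{1/4}f(z^{-1})+z^{-1/4}f(z).
\]
This ring is a domain, so $f(z)=f(z^{-1})$. We may thus number the $y_i$ so that $y_{g+1-i}=-y_i$. The pairs $i\leq j$ counted in \eqref{eq:count} are those with $y_i+y_j\geq\frac12$. There are as many pairs with negative sum as with positive sum, and at least $\lceil g/2\rceil$ pairs have sum zero. The count is therefore at most
\[
\frac12\left(\frac{g(g+1)}2-\left\lceil\frac g2\right\rceil\right)=\left\lfloor\frac{g^2}4\right\rfloor.\qedhere
\]
\end{proof}

\subsection{Horizontality of the flag}

\begin{proposition}\label{prop:horizontal}
Let $K$ be a finitely generated extension of $k$, with separable closure $L$ and algebraic closure $\Omega$. Suppose that $A$ is supersingular and is defined over $K$, and let $v$ be a valuation on $N$ satisfying \eqref{eq:half}. Then $\Phi_v$ is the base change of a flag in $H^1_{\dR}(A/L)$ that is horizontal for the Gauss--Manin connection.
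\end{proposition}

\begin{proof}
Let $A_0$ be a supersingular abelian variety of dimension $g$ over $k$, and choose an isogeny between $A$ and $A_0$ over $\Omega$. Homomorphisms of abelian varieties over $\Omega$ descend to $L$, so this isogeny is defined over a finite separable extension $K'$ of $K$.

Let $R$ be a Cohen ring of $K'$, and choose a $W(k)$-algebra map $R\to O$ lifting $K'\subseteq\Omega$. Evaluating the Dieudonn\'e crystal of $A_{K'}$ on $R$ gives a free $R$-module $M_R$ with a connection. Its reduction modulo $p$ is $H^1_{\dR}(A/K')$ with the Gauss--Manin connection, and $M_R\otimes_RO=M$. Put $N_0=H^1_{\crys}(A_0/W(k))[1/p]$. The isogeny gives compatible identifications
\[
M_R[1/p]=N_0\otimes_{W(k)}R,\qquad N=N_0\otimes_{W(k)}O.
\]
In the first, the elements of $N_0$ are horizontal. The second respects Frobenius.

For $r\in\R$, let $\Lambda_r=\{y\in N:v(y)\geq r\}$. By \eqref{eq:half}, the operator $F^2/p$ maps this lattice bijectively onto itself. Since $\Omega$ is algebraically closed, $\Lambda_r$ has a basis fixed by $F^2/p$. The fixed vectors in $N$ all lie in $N_0$, because in both spaces the fixed vectors form a $\Q_{p^2}$-vector space of dimension $2g$. Therefore $\Lambda_r=\Lambda_{r,0}\otimes O$ for a lattice $\Lambda_{r,0}\subset N_0$.

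The module $M_R\cap(\Lambda_{r,0}\otimes R)$ is an intersection of two lattices that are stable under the connection, so it is itself stable. Its image in $M_R/pM_R$ is thus horizontal. Since $R\to O$ is flat, the base change of this image to $\Omega$ is the image of $M\cap\Lambda_r$ in $\overline M$. These images are the members of $\Phi_v$.
\end{proof}

\section{The dimension of $\T_g\cap\Ss_g$}\label{sec:dimension}

We use the Ax--Schanuel theorem of Mok, Pila and Tsimerman in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{MPT}}]\label{thm:AS}
Let $U$ be an irreducible germ of an analytic subset of $\hg$. Let $Z$ be its Zariski closure in the Lagrangian Grassmannian, and let $Y$ be the Zariski closure of $q(U)$ in $\A_\C$. Then
\[
\dim U\leq\dim Z+\dim Y-d(Y).
\]
\end{theorem}

\subsection{From large characteristic to characteristic zero}

\begin{proposition}\label{prop:transfer}
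Let $g\geq2$ and $w\geq1$, and suppose that $\dim\M_g^{\sss}\geq w$ for infinitely many primes $p$. Then there is a family of Jacobians $Y\subseteq\A_\C$ such that
\[
w\leq\dim Y-\tfrac12d(Y).
\]
If $d(Y)=g(g+1)/2$, then moreover $w\leq\dim Y-g(g+1)/2+\lfloor g^2/4\rfloor$.
\end{proposition}

\begin{proof}
Fix a non-principal ultrafilter on the set of primes $p>3$ in question. We say that a statement holds for \emph{almost all} $p$ if it holds on a set in this ultrafilter. Let $\HH$ be the first relative de Rham cohomology of the universal abelian scheme over $\A$, with its Hodge filtration and Gauss--Manin connection.

\medskip\noindent\textbf{Germs in characteristic $p$.}
For each such $p$, choose an irreducible subvariety of $\A_k$ of dimension $w$ whose geometric generic point is the Jacobian of a smooth supersingular curve. Let $K_p$ be its function field, with separable closure $L_p$ and algebraic closure $\Omega_p$. Let $x_p\in\A(\Omega_p)$ be the geometric generic point.

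Choose a separating transcendence basis $u_1,\ldots,u_w$ of $K_p/k$, and write $t=(t_1,\ldots,t_w)$. By Hensel's lemma, there is a unique $k$-algebra map $L_p\to\Omega_p[[t]]$ that sends $u_i$ to $u_i+t_i$ and reduces modulo $(t)$ to the inclusion. It defines a morphism
\[
\gamma_p:\Spec\Omega_p[[t]]\longrightarrow\Spec L_p\longrightarrow\A.
\]
This is a formal germ in $\A_{\Omega_p}$ centered at $x_p$. Its differential at the origin is injective, since $u_i-u_i(x_p)$ pulls back to $t_i$.

\medskip\noindent\textbf{The limit germ.}
The fields $\Omega_p$ are countable. Their ultraproduct is therefore algebraically closed of characteristic $0$ and has the cardinality of the continuum, and we identify it with $\C$. For every $n$, the ultraproduct of the rings $\Omega_p[t]/(t)^n$ is $\C[t]/(t)^n$. As $\A$ is of finite type over $\Z$, the truncations of the $\gamma_p$ define a morphism
\[
\gamma:\Spec\C[[t]]\longrightarrow\A
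\]
whose differential at the origin is injective. Let $x$ be its center, and let $Y\subseteq\A_\C$ be the Zariski closure of its image.

Each $\gamma_p$ factors through the closure in $\A$ of the locus of Jacobians, so $Y$ lies in the complex Torelli locus. Each $x_p$ lifts to the moduli scheme of smooth curves with level structure, so $x$ does too. The Jacobians of smooth curves form an open subset of the Torelli locus. Hence $Y$ is a family of Jacobians.

Choose $\tau\in\hg$ above $x$, and lift $\gamma$ to a formal germ $\widetilde\gamma$ at $\tau$. The holomorphic functions at $\tau$ that vanish on $\widetilde\gamma$ form a prime ideal, which defines an irreducible analytic germ $U$. We have $\dim U\geq w$, because the completed local ring of $U$ surjects onto $\C[[t]]$. The Zariski closure of $q(U)$ is $Y$. Let $Z$ be the Zariski closure of $U$ in the Lagrangian Grassmannian. By Theorem~\ref{thm:AS},
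\begin{equation}\label{eq:AS}
w\leq\dim Z+\dim Y-d(Y).
\end{equation}

It remains to bound $\dim Z$. The preimage in $\hg$ of the smallest weakly special subvariety containing $Y$ is a locally finite union of weakly special domains of dimension $d(Y)$. One of these contains $U$. Write it as $D=G'(\R)^+\tau$, in the notation of Definition~\ref{def:ws}, and let $\g'_\C$ be the complex Lie algebra of $G'$. Then $Z$ is contained in the compact dual $\check D=G'(\C)\tau$. With the notation of Section~\ref{sec:crystal}, now used over $\C$, we have
\begin{equation}\label{eq:tangentD}
T_\tau\check D=t(\g'_\C),\qquad \dim t(\g'_\C)=d(Y).
\end{equation}

\medskip\noindent\textbf{The limit flag.}
Let $\X\to\A$ and $\widetilde x\in\X(\C)$ be given by Lemma~\ref{lem:tensors}. Since $\X$ is of finite type over $\Z$, the point $\widetilde x$ is represented by points $\widetilde x_p\in\X(\Omega_p)$ lying above $x_p$ for almost all $p$. For these $p$, the abelian variety at $x_p$ has a reductive structure $(\G_p,\g'_p)$, and the ultraproduct of the spaces $\overline\g'_p$ is $\g'_\C$.

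Choose a valuation as in Lemma~\ref{lem:fixed}, and let $\Phi_p$ be its flag. By Proposition~\ref{prop:horizontal}, this flag is defined over $L_p$ and is horizontal. Choose a basis of the de Rham cohomology over $L_p$ such that the Hodge filtration and every member of $\Phi_p$ are spanned by subsets of the basis. We may assume that the corresponding sets of indices are the same for almost all $p$.

Pull these bases back to $\gamma_p^*\HH$ and pass to the ultraproduct modulo each power of $(t)$. We obtain a basis of $\gamma^*\HH$ over $\C[[t]]$ in which the same sets of indices describe the Hodge filtration and a flag $\Phi$. Horizontality of a flag means that certain entries of the connection matrices vanish. This condition passes to the limit, so $\Phi$ is horizontal.

Trivialize $\gamma^*\HH$ by horizontal sections. Then $\Phi$ becomes a constant flag in $H_\C$, and the Hodge filtration becomes the formal germ $\widetilde\gamma$. Let $P_\Phi\subseteq\GL(H_\C)$ be the stabilizer of $\Phi$. The automorphism that sends the value of our basis at $t=0$ to the basis itself lies in $P_\Phi(\C[[t]])$, and it carries $\tau$ to $\widetilde\gamma$. Hence $\widetilde\gamma$ factors through the orbit $\Sigma=P_\Phi\tau$. This orbit is a smooth locally closed subvariety of the Grassmannian of $g$-planes in $H_\C$, with tangent space $t(\q_\Phi)$ at $\tau$.

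It follows that a neighborhood of $\tau$ in $Z$ is contained in $\check D\cap\Sigma$. Therefore
\[
\dim Z\leq\dim\big(t(\g'_\C)\cap t(\q_\Phi)\big).
\]
Dimensions of images and intersections of subspaces are preserved by ultraproducts. Proposition~\ref{prop:half} and \eqref{eq:tangentD} now give $\dim Z\leq d(Y)/2$. If $d(Y)=g(g+1)/2$, then $G'=\Sp(H)$, and the second part of Proposition~\ref{prop:half} gives $\dim Z\leq\lfloor g^2/4\rfloor$. Substituting these bounds in \eqref{eq:AS} completes the proof.
\end{proof}

\subsection{Computing the dimension}

\begin{theorem}\label{thm:smooth}
For every $g\geq2$, we have $\dim\M_g^{\sss}\leq 3g/4$ for all but finitely many primes $p$.
\end{theorem}

\begin{proof}
Suppose not, and apply Proposition~\ref{prop:transfer} with $w=\lfloor3g/4\rfloor+1$. If the resulting family $Y$ has $d(Y)<g(g+1)/2$, then Theorem~\ref{thm:complex} gives $w\leq\dim Y-\frac12d(Y)\leq3g/4$, a contradiction. Otherwise,
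\[
w\leq 3g-3-\frac{g(g+1)}2+\left\lfloor\frac{g^2}4\right\rfloor.
\]
The right-hand side equals $1,2,3,3,3,2,1$ for $g=2,\ldots,8$, respectively, and is negative for $g\geq9$. It is thus at most $3g/4$ for every $g\geq2$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $p_0(g)$ so that the bound of Theorem~\ref{thm:smooth} holds in every genus $2\leq h\leq g$ when $p>p_0(g)$. In genus $1$, the supersingular locus is finite. A point of $\T_g\cap\Ss_g$ is a product of Jacobians of smooth supersingular curves of genera $h_1,\ldots,h_s$, with $\sum h_i=g$. For $p>p_0(g)$, the points arising from a given partition form a set of dimension at most $\sum 3h_i/4=3g/4$. There are finitely many partitions, so $\dim(\T_g\cap\Ss_g)\leq\lfloor3g/4\rfloor$.

For the lower bound, let $p$ be arbitrary. The locus $\T_4$ has codimension $1$ in the smooth stack $\A_4$. It meets $\Ss_4$, since both contain the fourth power of a supersingular elliptic curve. As $\Ss_4$ is pure of dimension $4$, we get $\dim(\T_4\cap\Ss_4)\geq3$. Write $g=4s+r$ with $0\leq r\leq3$, and let $\Ss_0$ be a point. Since $\T_r=\A_r$, taking products gives a map
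\[
(\T_4\cap\Ss_4)^s\times\Ss_r\longrightarrow\T_g\cap\Ss_g.
\]
Its fibers are finite, because a principally polarized abelian variety decomposes uniquely into indecomposable factors. For $0\leq r\leq3$ we have $\lfloor r^2/4\rfloor=\lfloor3r/4\rfloor$. Hence
\[
\dim(\T_g\cap\Ss_g)\geq3s+\left\lfloor\frac{3r}4\right\rfloor=\left\lfloor\frac{3g}4\right\rfloor.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first statement follows from Theorem~\ref{thm:smooth} and the choice of $p_0(g)$. For the second, $\Ss_5$ has codimension $9$ in the smooth stack $\A_5$. So every component of its preimage in $\M_5$ has dimension at least $12-9=3$. By the first statement, it has dimension at most $3$.
\end{proof}

Theorem~\ref{thm:complex} is a statement over $\C$, and the results of Section~\ref{sec:crystal} hold for every $p$. The restriction on the characteristic enters only through Proposition~\ref{prop:transfer}, which connects them.

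\medskip\noindent\textbf{Question.} Is $\dim(\T_g\cap\Ss_g)=\lfloor3g/4\rfloor$ for all $g$ and all $p$? By the proof of Theorem~\ref{thm:main}, this is equivalent to the bound $\dim\M_g^{\sss}\leq3g/4$ for all $g\geq2$ and all $p$.

\appendix

\section{Hodge tensors in characteristic $p$}\label{app:tensors}

This appendix explains how a Shimura subvariety provides the reductive structures of Definition~\ref{def:structure}. The material is standard; see \cite[\S1.5, \S\S2.2--2.3]{Kisin}. We need only a weak form, since we are free to discard finitely many primes.

\begin{lemma}\label{lem:tensors}
Let $(G,X)$, $G'$ and $\tau$ be as in Definition~\ref{def:ws}. There are a smooth scheme $\X$ of finite type over $\Z$, a morphism $\X\to\A$, a point $\widetilde x\in\X(\C)$ above $q(\tau)$, and a subbundle $\g'_\X\subseteq\End(\HH_\X)$ with the following properties.
\begin{enumerate}
\item The comparison isomorphism $\HH_{\widetilde x}\cong H_\C$ determined by $\tau$ identifies the fiber of $\g'_\X$ at $\widetilde x$ with $\g'_\C$.
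\item Let $y\in\X(\Omega)$, where $\Omega$ is algebraically closed of positive characteristic. Then the abelian variety at $y$ has a reductive structure $(\G,\g')$ for which $\overline\g'$ is the fiber of $\g'_\X$ at $y$. If $G'=\Sp(H)$, this structure is $(\GSp(M),\mathfrak{sp}(M))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G$ is reductive, and it contains the scalars because it contains the image of the weight homomorphism. It is therefore the stabilizer of finitely many tensors $s_\beta\in\bigoplus_j\End(H)^{\otimes j}$. We include among them a $G$-equivariant projector from $\End(H)$ onto the Lie algebra of $G'$.

Take the connected component containing the image of $\tau$ in a Shimura variety for $(G,X)$ of sufficiently small level. It maps to $\A_\C$, and both the component and the map are defined over a number field. Since Hodge classes on abelian varieties are absolutely Hodge \cite{DeligneHodge}, after enlarging this field the de Rham realizations of the $s_\beta$ are defined over it. They are horizontal.

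Spread out these data and invert finitely many primes. We obtain a smooth scheme $\X$ over $\Z$, mapping to $\A$, on which the de Rham tensors are defined and horizontal. Inverting further primes, we may assume that their stabilizer is a connected reductive group scheme, and that the Hodge filtration is \'etale locally split by a cocharacter of this group. As the group contains the scalars, the cocharacter can be normalized as in Definition~\ref{def:structure}. Let $\g'_\X$ be the image of the projector, and let $\widetilde x$ be the image of $\tau$. This gives the first statement. If $G'=\Sp(H)$, then $G=\GSp(H)$, and we may also assume that the group and the subbundle are $\GSp(\HH_\X)$ and $\mathfrak{sp}(\HH_\X)$.

By smoothness, a point $y\in\X(\Omega)$ lifts to $\X(W(\Omega))$. The de Rham cohomology at such a lift is the crystalline cohomology $M$ at $y$. Pulling back the group and the subbundle defines $(\G,\g')$, and the Killing form makes $\g'[1/p]$ self-dual.

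It remains to check that the tensors are $F$-invariant. Being horizontal, they define sections of $F$-isocrystals on the smooth scheme $\X\otimes\mathbb F_p$. By the theorem of Blasius and Wintenberger \cite{Blasius}, Hodge classes on abelian varieties over number fields are compatible with the $p$-adic comparison isomorphism. Their crystalline realizations at places of good reduction are therefore Frobenius invariant. Every closed point of $\X\otimes\mathbb F_p$ lifts to a point over a number field, so the horizontal section $F(s_\beta)-s_\beta$ vanishes at every closed point. Hence it vanishes identically, and in particular at $y$.
\end{proof}

\end{document}
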